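\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\PP{\mathbb P}
\def\Gb{\overline\Gamma}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Cent}{Cent}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}

\title{Bi-interpretability of uniform higher rank lattices with the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

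\begin{document}
\maketitle

\begin{abstract}
We show that a centerless irreducible uniform lattice of higher rank in characteristic zero is bi-interpretable with the ring $\Z$ as soon as one non-compact simple factor of the ambient group is not locally isomorphic to $\SL_n(\C)$, $\SL_n(\mathbb H)$, $\SO(7,1)$ or $E_6^{-26}$. Among uniform lattices, this was known only for orthogonal ones in at least nine variables. The new cases include all irreducible uniform lattices in $\PGL_n(\R)$, $n\ge3$, in $\PGL_2(\R)^2$ and in $\PGL_2(\Q_p)\times\PGL_2(\Q_q)$. The proof makes no use of congruence subgroups.
\end{abstract}

\section{Introduction}

The first order theory of a lattice is expected to reflect the rank of the ambient group. Torsion-free uniform lattices of rank one are hyperbolic, so they are stable by a theorem of Sela \cite{Sel}, and cannot interpret arithmetic. Avni and Meiri \cite{AM} conjectured that an irreducible lattice is bi-interpretable with the ring $\Z$ exactly when the rank is at least two.

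Following the work of Avni, Lubotzky and Meiri on first order rigidity \cite{ALM}, bi-interpretability was proved in \cite{AM} for centerless higher rank congruence subgroups in two families. The first consists of the isotropic groups, which give the non-uniform lattices. The second consists of the spin groups of quadratic forms in at least $9$ variables that have Witt index at least $2$ at one of the places defining the lattice. Assuming the Generalized Riemann Hypothesis, some spin lattices with non-trivial center were added in \cite{AM2}. These proofs adapt arguments from the Congruence Subgroup Problem, which is open for groups coming from division algebras. Here we treat uniform lattices by a different method.

\begin{setting}\label{set:main}
$K$ is a number field and $S$ is a finite set of its places that includes the archimedean ones. $G$ is an absolutely simple adjoint $K$-group which is anisotropic over $K$, and
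\[
r:=\sum_{v\in S}\rank_{K_v}G\ge2 .
\]
$\Gamma\subset G(K)$ is any $S$-arithmetic subgroup. We denote by $S_0$ the set of $v\in S$ for which $G(K_v)$ is non-compact.
\end{setting}

By Margulis's Arithmeticity Theorem \cite{Mar}, these groups are the centerless irreducible uniform lattices of higher rank in characteristic zero. We prove:

\begin{theorem}\label{thm:main}
Under Setting \ref{set:main}, $\Gamma$ is bi-interpretable with the ring $\Z$, except possibly when all places in $S_0$ are archimedean and one of the following holds:
\begin{enumerate}[(i)]
\item For every $v\in S_0$, $G(K_v)$ is locally isomorphic to some $\SL_n(\C)$ or $\SL_m(\mathbb H)$.
\item For every $v\in S_0$, $G(K_v)$ is locally isomorphic to $E_6^{-26}$.
\item $G$ is a triality form of $D_4$ and, for every $v\in S_0$, $G(K_v)$ is locally isomorphic to $\SO(7,1)$.
\end{enumerate}
\end{theorem}

There are no exceptions in types $B_n$ and $C_n$ ($n\ge2$), non-triality $D_n$ ($n\ge4$), $E_7$, $E_8$, $F_4$ and $G_2$. In particular, the theorem contains the uniform case of \cite{AM}. There are also no exceptions, in any type, when the ambient group has a non-compact $p$-adic factor. Two examples are the projective unit group of an order in a cubic division algebra over $\Q$, and that of the Hamilton quaternions over $\Z[1/15]$.

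The consequences of bi-interpretability drawn in \cite{AM} carry over. The last of them uses a result of Khelif \cite[Lemma 1]{Kh}.

\begin{corollary}
Let $\Gamma$ be as in Setting \ref{set:main} and outside cases (i)--(iii). Then $\Gamma$ has an undecidable theory, its finitely generated subgroups are definable, and there is a first order sentence whose only finitely generated model is $\Gamma$.
\end{corollary}

Theorem \ref{thm:main} is deduced from the following statement, which also covers some groups in the exceptional list.

\begin{theorem}\label{thm:cases}
Under Setting \ref{set:main}, $\Gamma$ is bi-interpretable with $\Z$ in each of the following cases:
\begin{enumerate}[(A)]
\item Some $v\in S_0$ is non-archimedean, or is real with $G(K_v)$ not locally isomorphic to $\SL_n(\mathbb H)$, $\SO(2n-1,1)$ or $E_6^{-26}$.
\item $G$ is a non-triality form of $D_n$, $n\ge3$, and every $v\in S_0$ is real with $G(K_v)$ locally isomorphic to $\SO(2n-1,1)$.
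\item $K$ has a complex place, and $\rank_LG\ge2$ for some quadratic extension $L/K$.
\end{enumerate}
\end{theorem}

In all three cases we show that every Zariski closed relation on $\Gamma$ is definable. In cases (A) and (B), the starting point is that the size of a centralizer is a first order invariant which detects whether an element is elliptic. (Ranks of centralizers were used by Prasad and Raghunathan \cite{PrRa} to recover the rank of the ambient group from a lattice.) This makes the topology near one point of a compactification of $\Gamma$ definable, and we then recover an adjoint representation by differentiating words. In case (C), we interpret the spherical building of $G$ over $L$.

\begin{remark}
We do not settle the whole conjecture, even for centerless lattices of higher rank. Suppose that $K$ is totally imaginary, $G=\PGL_1(\mathcal D)$ for a division algebra $\mathcal D$ of prime degree, and $\Gamma$ is torsion-free. Then the centralizers of non-trivial elements are all isomorphic to $\Z^r$, and distinct ones meet trivially. Neither of our methods extracts anything from them.
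\end{remark}

Section \ref{sec:logic} reduces bi-interpretability to the definability of Zariski closed relations. Cases (A) and (B) occupy \S\ref{sec:nbhd} and \S\ref{sec:rel}, and case (C) is the subject of \S\ref{sec:building}. The two theorems are assembled in \S\ref{sec:bi}.

\section{Model theory}\label{sec:logic}

Definability is always with parameters. For imaginaries, uniformly definable collections and bi-interpretations we follow \cite[\S2]{AM}. Varieties and constructible sets are over $\overline\Q$, and a map is constructible if its graph is. We view $G$ as a group of matrices via the adjoint representation.

We use the structure theory of \cite{BT} and the following facts, for which see \cite{PR,Mar}. The group $\Gamma$ is finitely generated and Zariski dense. Since $G$ is anisotropic, the elements of $G(K)$ are semisimple, every connected $K$-subgroup $J$ of $G$ is reductive, and $J\cap\Gamma$ is cocompact in $\prod_{v\in S}J(K_v)$. If $J$ is a torus, then
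\begin{equation}\label{eq:units}
J\cap\Gamma\ \text{ is finitely generated of rank }\ \sum_{v\in S}\rank_{K_v}J .
\end{equation}
The torsion elements of $G(K)$ have bounded order.

\begin{definition}
A set $X\subseteq\Gamma$ is Zariski-definable if $Z\cap X^n$ is definable, for every $n$ and every Zariski closed (equivalently, constructible) $Z\subseteq G^n$.
\end{definition}

The dichotomy in the next proof is borrowed from the work of Edgar and Miller on subrings of $\R$ \cite{EM}.

\begin{proposition}\label{prop:criterion}
If $\Gamma$ is Zariski-definable, then it is bi-interpretable with $\Z$.
\end{proposition}

\begin{proof}
Let $A\subset K$ be the set of matrix entries of elements of $\Gamma$, and let $A_m$ be the set of entries of elements of word length at most $m$. By the Tits alternative, $|A_m|\ge c^m$ for some $c>1$. There are $q,C\in\mathbb N$ such that the elements of $A_m$ lie in $q^{-m}\mathcal O_K$ and have all archimedean absolute values at most $C^m$. So there is a constant $C_1$ such that, for any fixed $y_1,\dots,y_s\in K$,
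\[
|y_1A_m+\dots+y_sA_m|=O(C_1^m).
\]
If $(a_i)\mapsto\sum y_ia_i$ is injective on $A^s$, it follows that $c^s\le C_1$. Choose $y_1,\dots,y_s$ with this injectivity property and with $s$ maximal. Appending any $y\in K$ destroys injectivity, so
\begin{equation}\label{eq:field}
y=\frac{\sum_i y_i(a_i-a_i')}{a-a'}\qquad\text{for some }a_i,a_i',a,a'\in A,\ a\ne a'.
\end{equation}
Represent $y$ by $2s+2$ elements of $\Gamma$ together with $2s+2$ matrix positions. Equality, addition and multiplication of the represented numbers are polynomial conditions on the entries, so they are definable. This interprets the field $K$ in $\Gamma$, and the map sending $\gamma\in\Gamma$ to its entries in the interpreted field is definable.

By J.~Robinson \cite{Rob}, $\Z$ is definable in $K$. A $\Q$-basis then makes $K$ bi-interpretable with $\Z$. As $\Gamma$ is a recursively enumerable set of matrices, it is definable in $K$. We have just seen that the resulting self-interpretation of $\Gamma$ is trivial. That of $K$ is given by the rational function \eqref{eq:field}, so it is trivial too.
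\end{proof}

\begin{lemma}\label{lem:extend}
Let $X$ be Zariski-definable, let $Y\subseteq X^m\times\Gamma$ be definable, and let $\theta:G^m\to G$ be a constructible map such that $x=\theta(y)$ for all $(y,x)\in Y$. Then the union of $X$ and the projection of $Y$ to $\Gamma$ is Zariski-definable. In particular, $(X\cup X^{-1}\cup\Phi)^n$ is Zariski-definable, for every finite $\Phi\subset\Gamma$ and every $n$.
\end{lemma}

\begin{proof}
Pull a closed condition back by $\theta$ and quantify existentially over $y$. For the last claim, apply this repeatedly to inversion, multiplication and constant maps.
\end{proof}

\begin{proposition}\label{prop:linear}
Let $\Omega\subseteq G$ be Zariski open and let $\varphi:\Omega\to\GL_n$ be a non-constant morphism, both defined over a number field $K'\supseteq K$, such that $\varphi(\Omega(K'))$ acts irreducibly on $K'^n$. Let $D\subseteq\Gamma\cap\Omega$ and $D_0\subseteq\Gamma$ be definable sets such that $D_0$ is Zariski dense and $\Omega\cap D_0D_0D_0\subseteq D$. Assume that
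\[
\{(x_1,\dots,x_m)\in D^m\mid p(\varphi(x_1),\dots,\varphi(x_m))=0\}
\]
is definable, for every non-commutative polynomial $p$ over $\Z$. Then $D_0$ is Zariski-definable.
\end{proposition}

\begin{proof}
The set $D$ is Zariski dense. Let $R$ be the finite dimensional $\Q$-algebra generated by $\varphi(D)$. The module $\overline\Q^n$ is a sum of Galois conjugates of one simple submodule. Let $\varphi_0$ be the restriction of $\varphi$ to this submodule. The algebra $R$ acts faithfully on it and spans its endomorphism algebra. Hence $R$ has no nilpotent ideals, and its center $F$ consists of scalars. Thus $R$ is central simple over the field $F$, and the trace on the submodule is the reduced trace $R\to F$.

Choose $a\in R$ such that the regular function $f(x)=\tr(a\varphi_0(x))$ on $\Omega$ is non-constant. Every $F$-linear endomorphism of $R$ has the form $z\mapsto\sum a_izb_i$. So, for $x\in D$, the element $f(x)\in F\subseteq R$ is given by a fixed polynomial over $\Q$ in $\varphi(x)$ and finitely many constants from $\varphi(D)$. Each element of $F$ is also a polynomial in such constants. A polynomial equation over $\overline\Q$ in unknowns from $F$ is equivalent to finitely many equations over $F$. Therefore every constructible condition on $(f(x_1),\dots,f(x_m))$ is definable on $D^m$.

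Let $x\ne x'$ be points of $G(\overline\Q)$. The rational functions $f(hxh')$ and $f(hx'h')$ of $(h,h')$ are distinct. Otherwise $f$ would be invariant under left translation by all conjugates of $x'x^{-1}$, and these generate $G$. Hence there are $h,h'\in D_0$ for which both values are defined and differ. This is an open condition on $(x,x')$, so a finite set $\Phi$ of pairs $(h,h')$ suffices for all $x\neq x'$.

Partition $G$ according to the set of $(h,h')\in\Phi$ for which $hxh'\in\Omega$. The induced partition of $D_0$ is definable, because for $x\in D_0$ the condition says that $hxh'\in D$. On each part, $x\mapsto(f(hxh'))$ is injective, so it has a constructible inverse. A closed condition on a tuple from $D_0$ is thus, on each product of parts, a constructible condition on values of $f$ at points of $D$.
\end{proof}

\section{Definability of neighborhoods}\label{sec:nbhd}

\subsection{Statement of the results}

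In this section and the next we assume (A) or (B). Let $\widetilde G$ be the simply connected cover of $G$ and let $\mathcal G=\prod_{v\in S_0}\widetilde G(K_v)$. The preimage $\widetilde\Gamma\subset\widetilde G(K)$ of $\Gamma$ is an irreducible uniform lattice in $\mathcal G$, and its image has finite index in $\Gamma$.

By weak approximation for maximal tori \cite[\S7.1]{PR}, there is a maximal $K$-torus $T$ that contains a maximal $K_v$-split torus $A_v$, for every $v\in S_0$. Choose a set $\Delta_v$ of simple roots for $A_v$, and let $I$ be the disjoint union of the $\Delta_v$, so that $|I|=r$.

For $i\in\Delta_v$, let $P_i$ be the maximal $K_v$-parabolic that omits $i$. Let $\eta_i$ span the top exterior power of the Lie algebra of its unipotent radical, and let $V_i$ be the $G(K_v)$-module generated by $\eta_i$. This module is absolutely irreducible, and $P_i$ is the stabilizer of the line $[\eta_i]$. If $\omega_i$ is the $A_v$-weight of $\eta_i$, then its weight space is $[\eta_i]$, $\omega_i-i$ is a weight, and all remaining weights are lower than $\omega_i-i$. Let $\zeta_i\in V_i^*$ be the coordinate of $\eta_i$ in the weight decomposition.

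\begin{setting}\label{set:pi}
Fix $v_0\in S_0$ and $\alpha\in\Delta_{v_0}$. Write $k,V,\eta,\zeta,\omega$ for $K_{v_0},V_\alpha,\eta_\alpha,\zeta_\alpha,\omega_\alpha$.
\begin{enumerate}
\item $MU$ is the standard $k$-parabolic whose Levi subgroup $M$ has $\alpha$ as its only simple root, $MU^-$ is its opposite, and $\widetilde M$ is the preimage of $M$ in $\widetilde G$.
\item $V'\subseteq V$ is the sum of the weight spaces of $\omega-j\alpha$, $j\ge0$, and $\pi\in\End V$ is the projection onto $V'$ along the other weight spaces.
\item $\Gb$ and $\widehat\Gamma$ are the closures of $\Gamma$ in $\PP(\End V)$ and in $\prod_{i\in I}\PP(\End V_i)$. The point $\hat\pi$ of the latter space has $\pi_\alpha=\pi$ and $\pi_i=\eta_i\otimes\zeta_i$ for $i\ne\alpha$.
\item $\Lambda=\Cent_\Gamma(t_0)$, where $t_0\in T\cap\Gamma$ satisfies $|\beta(t_0)|_{v_0}>1$ for every root $\beta$ of $T$ whose restriction to $A_{v_0}$ is positive.
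\end{enumerate}
\end{setting}

The space $V'$ is the space of $U$-fixed vectors, and it is an absolutely irreducible $M$-module. The map $\pi$ commutes with $M$, and $u\pi=\pi=\pi u^-$ for $u\in U$ and $u^-\in U^-$. Hence
\begin{equation}\label{eq:cell}
\pi\,u^-mu\,\pi=m\pi\qquad(m\in M).
\end{equation}
If $\rank_kG=1$, then $M=G$ and $\pi=1$. The element $t_0$ exists because $T\cap\Gamma$ is cocompact. Its centralizer normalizes the standard minimal $k$-parabolic and its opposite. So $\Lambda$ is a definable group with $T\cap\Gamma\subseteq\Lambda\subset M(k)$.

We use repeatedly that multiplication in $\PP(\End V)$ is continuous wherever the product is non-zero.

\begin{lemma}\label{lem:mixing}
\begin{enumerate}
\item $g\hat\pi h\in\widehat\Gamma$, for all $g,h\in\mathcal G$.
\item $\pi$ is a limit of elements of $\Lambda$.
\item There is a compact symmetric set $\mathcal C\subset\mathcal G$ such that $\mathcal G=\mathcal C\widetilde\Lambda\mathcal C$, where $\widetilde\Lambda\subset\widetilde\Gamma$ is the preimage of $T\cap\Gamma$.
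\end{enumerate}
\end{lemma}

\begin{proof}
Choose $a\in\mathcal G$ above $\prod A_v$ with $\alpha(a)=1$ and $|i(a)|>1$ for all $i\ne\alpha$. Then $a^n\to\hat\pi$. Since $r\ge2$, the sequence $a^n$ leaves every compact set.

By strong approximation, no factor of $\mathcal G$ has invariant vectors in $L^2_0(\mathcal G/\widetilde\Gamma)$. So $\mathcal G$ is mixing on $\mathcal G/\widetilde\Gamma$, by the Howe--Moore theorem \cite{HM}. Hence, for every identity neighborhood $O$, the lattice $\widetilde\Gamma$ meets $gOa^nOh$ for all large $n$. This gives 1.

The group $\widetilde\Lambda$ is cocompact in the preimage of $\prod_{v\in S_0}T(K_v)$. So there are $n_j\to\infty$ with $a^{n_j}\to1$ modulo $\widetilde\Lambda$, which gives 2. Together with the Cartan decomposition, cocompactness gives 3.
\end{proof}

For $X\subseteq\Gamma$, let $\overline X$ be its closure in $\Gb$ and let $X^\circ=\Gb\smallsetminus\overline{\Gamma\smallsetminus X}$. Thus $X^\circ$ is open, $X^\circ\subseteq\overline X$ and $\Gamma\cap X^\circ\subseteq X$. We call $X$ a \emph{$\pi$-neighborhood} if $\pi\in X^\circ$.

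\begin{proposition}\label{prop:nbhd}
In cases (A) and (B), one can choose $v_0$ and $\alpha$ so that every neighborhood of $\pi$ in $\Gb$ contains a definable $\pi$-neighborhood.
\end{proposition}

\subsection{Proof of Proposition \ref{prop:nbhd} in case (A)}

Let $v_0$ be the place given by (A). Choose $\alpha$ so that the derived group of $M$ has a $k$-anisotropic maximal torus. If $k$ is non-archimedean, any $\alpha$ will do \cite[Theorem 6.21]{PR}. If $k=\R$, the choice fails only when the non-compact simple factor of $M$ is locally $\SO(2j+1,1)$, that is, when $\alpha$ has even multiplicity and $2\alpha$ is not a root. By the tables of multiplicities \cite[Chapter X]{Hel}, this happens for all simple roots only in the three families excluded in (A).

Let $\mathcal B=M(k)[\eta]\subset\PP(V')$. This is the set of minimal $k$-parabolics of $M$. Let $e\in\widetilde M(k)$ be a strongly regular element of an anisotropic maximal torus of the derived group. A semisimple element of a proper parabolic lies in a Levi subgroup, so it centralizes a non-central split torus. Hence
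\begin{equation}\label{eq:elliptic}
e\text{ has no fixed point in }\mathcal B .
\end{equation}

Let $E$ be the set of $g\in\Gamma$ such that the center $Z_g$ of $\Cent_\Gamma(g)$ has rank less than $r$. If the prime $\ell$ exceeds the orders of all torsion elements, this says that $[Z_g:Z_g^\ell]<\ell^r$. So $E$ is definable. Recall that an endomorphism is proximal if it has a unique eigenvalue of maximal modulus and this eigenvalue is simple. This is an open condition.

\begin{lemma}\label{lem:E}
\begin{enumerate}
\item If $g\in\Gamma$ is proximal on every $V_i$, then $g\notin E$.
\item If $e'\in M(k)$ has no fixed point in $\mathcal B$ and $u\in U(k)$, then every $g\in\Gamma$ that is close enough to $e'\pi u$ in $\PP(\End V)$ belongs to $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Let $v\in S_0$ and let $T'$ be a maximal $K_v$-torus containing $g$. The function $\chi\mapsto\log|\chi(g)|_v$ is given by a real cocharacter $a$ of the split part of $T'$. After conjugating, $a$ is a dominant real cocharacter of $A_v$. Proximality says that $\langle i,a\rangle>0$ for all $i\in\Delta_v$. The moduli of the eigenvalues of $\Ad g$ therefore determine two opposite minimal parabolics, and $\Cent_G(g)$ lies in their intersection $\Cent_G(A_v)$. So $A_v$ is central in $\Cent_G(g)$. Now apply \eqref{eq:units} to the connected center of $\Cent_G(g)$.

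2. Suppose that $g_n\notin E$ and $g_n\to e'\pi u$. By \eqref{eq:units}, applied to the connected Zariski closure of $Z_{g_n}$, the element $g_n$ centralizes a maximal $k$-split torus. On each weight space of this torus, the eigenvalues of $g_n$ have a single modulus, whose logarithm is linear in the weight. The maximum is attained at an extremal weight. So $g_n$ has an eigenline in the compact set $G(k)[\eta]$ whose eigenvalue has maximal modulus. In the limit, $e'\pi u$ has an eigenline in $G(k)[\eta]$ with non-zero eigenvalue. This line lies in $V'$ and is fixed by $e'$.

It remains to see that $G(k)[\eta]\cap\PP(V')=\mathcal B$. By the Bruhat decomposition, a point of $G(k)[\eta]$ has the form $[bw\eta]$, with $w$ in the relative Weyl group and $b$ in the standard maximal unipotent subgroup. The lowest component of $bw\eta$ has weight $w\omega$. If the point lies in $\PP(V')$, then $w\omega\in\omega+\Z\alpha$, and comparing lengths gives $w\omega\in\{\omega,s_\alpha\omega\}$. So $[w\eta]\in\mathcal B$, and $b\in MU$ preserves $\mathcal B$.
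\end{proof}

\begin{lemma}\label{lem:scalar}
Let $\xi\in\End V$. If $\pi u\xi u^-\pi\in k\pi$ for all $u\in U(k)$ and $u^-\in U^-(k)$, then $\xi\in k\pi$.
\end{lemma}

\begin{proof}
By Zariski density, we may work over $\overline k$. Write $\pi u\xi u^-\pi=c(u,u^-)\pi$. Fix $u^-$, and define $c(g)=c(u,u^-)$ for $g\in U^-Mu$. By \eqref{eq:cell},
\[
\pi g\xi u^-\pi=c(g)\,\pi g\pi .
\]
So the rational function $c$ is regular on $U^-MU$, and also wherever $\zeta(g\eta)\ne0$.

These two open sets cover all the absolute Bruhat cells $B^-s_\beta B$ of codimension one. Indeed, an absolute simple root $\beta$ is either a root of $M$ or a root of the Levi subgroup of $P_\alpha$, and in the latter case $s_\beta$ fixes $[\eta]$. Hence $c$ is regular on $G$. It descends to the projective variety $U^-M\backslash G$, so it is constant.

Thus $c(u,u^-)$ does not depend on $u$. By symmetry it does not depend on $u^-$, so $\pi u(\xi-c\pi)u^-\pi=0$ identically. By irreducibility, $U^-V'$ spans $V$ and $\bigcap_u\ker(\pi u)=0$. Hence $\xi=c\pi$.
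\end{proof}

\begin{lemma}\label{lem:separate}
Let $\hat\xi=(\xi_i)\in\widehat\Gamma$ satisfy $\xi_\alpha\ne\pi$. There is $h\in\Gamma$ such that $xh\in E$ for all $x\in\Gamma$ close to $\pi$ in $\Gb$, and $xh\notin E$ for all $x\in\Gamma$ close to $\hat\xi$ in $\widehat\Gamma$.
\end{lemma}

\begin{proof}
Let $\eta'=s_\alpha\eta$ be the lowest weight vector of $V'$, and let $\zeta'\in V^*$ be its coordinate. By the Bruhat decomposition of $M$, the only zero of $\zeta$ on $\mathcal B$ is $[\eta']$, and the only zero of $\zeta'$ is $[\eta]$. So $\zeta(e\eta')\ne0$, by \eqref{eq:elliptic}. Take $b\in\widetilde M(k)$ above $A_{v_0}$ with $|\alpha(b)|>1$. Then $b^neb^{-n}\hat\pi\to\hat\nu$, where $\nu_\alpha=\eta\otimes\zeta'$ and $\nu_i=\pi_i$ for $i\ne\alpha$.

Let $m$ range over $\widetilde M(k)$. Let $u,u^-\in\mathcal G$ range over the elements whose $v_0$-components lie in $U,U^-$, and whose other components lie in the standard maximal unipotent subgroups and their opposites. We claim that $m,u,u^-$ can be chosen so that the maps $\xi_iu^-m\nu_im^{-1}u$, which have rank at most one, all have non-zero trace. The parameters range over Zariski dense subsets of irreducible varieties, so it is enough to treat each $i$ separately.

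For $i\ne\alpha$, the trace is $\zeta_i(u\xi_iu^-\eta_i)$. It is not identically zero, because the vectors $u^-\eta_i$ span $V_i$ and the forms $\zeta_iu$ span $V_i^*$.

For $i=\alpha$, the trace is $\zeta'(m^{-1}\vartheta m\eta)$, where $\vartheta=\pi u\xi_\alpha u^-\pi\in\End V'$. Suppose that it vanishes identically. By \eqref{eq:cell} and the density of $(U^-MU)(k)$ in $G(k)$, each non-zero $\vartheta$ is a projective limit of elements of $M(k)$. The top and bottom weight spaces of $V'$ are lines. So, by the Cartan decomposition of $M(k)$, either $\vartheta$ has rank one or it is proportional to an element of $M(k)$.

If $\vartheta=y\otimes\lambda$, then the trace is $\zeta'(m^{-1}y)\lambda(m\eta)$, which is not identically zero in $m$ because $V'$ is irreducible. In the other case, $\vartheta$ preserves $\mathcal B$, and the vanishing says that it fixes every point $m[\eta]$. These points are Zariski dense in an irreducible variety that spans $V'$, so $\vartheta$ is scalar. Thus $\vartheta$ is scalar for all $u,u^-$, and Lemma \ref{lem:scalar} gives $\xi_\alpha=\pi$. This contradiction proves the claim.

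Fix such $m,u,u^-$, and put $e'=mb^neb^{-n}m^{-1}$ and $\hat h=u^-e'\hat\pi u$. For large $n$, all components of $\hat\xi\hat h$ are proximal. Also, $\pi h_\alpha=e'\pi u$. By Lemma \ref{lem:mixing}, there are elements $h\in\Gamma$ arbitrarily close to $\hat h$. By Lemma \ref{lem:E}, any that is close enough is as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:nbhd} in case (A)]
Let $O$ be an open neighborhood of $\pi$. The set $\{\hat\xi\in\widehat\Gamma\mid\xi_\alpha\notin O\}$ is compact. So finitely many of the sets $Eh^{-1}$ from Lemma \ref{lem:separate} intersect in a definable $\pi$-neighborhood contained in $O$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:nbhd} in case (B)}

Here $|S_0|\ge2$. Take any $v_0\in S_0$. Then $\pi=1$, and near this point the topology of $\Gb$ is that of $G(k)$, with $k=\R$.

The group $G$ is isogenous to the special unitary group of a skew-hermitian form of rank $n$ over a quaternion $K$-algebra, possibly split. At each $v\in S_0$ the algebra splits. The form then becomes a quadratic space of signature $(2n-1,1)$, and a free submodule $P$ of rank one becomes a plane $P_v$.

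Call $P$ admissible if $P_{v_0}$ is positive definite and $P_v$ has signature $(1,1)$ for all other $v\in S_0$. By weak approximation, the planes $P_{v_0}$ with $P$ admissible are dense among the positive definite planes. For admissible $P$, the rotations of $P$ form a one dimensional $K$-torus. By \eqref{eq:units}, it contains an element $\gamma_P\in\Gamma$ of infinite order.

For admissible $P,P'$ and $g\in\Gamma$, let $J_g$ be the connected centralizer in $G$ of $\{\gamma_P,\,g\gamma_{P'}g^{-1}\}$. Let $E(P,P')$ be the set of $g$ for which $J_g\cap\Gamma$ is infinite. This says that the two elements commute with an element of infinite order, so $E(P,P')$ is definable. Put $\Sigma=P_{v_0}+gP'_{v_0}$.
\begin{enumerate}[(a)]
\item If $\Sigma$ is positive definite, then $J_g(k)$ contains the non-compact image of $\SO(\Sigma^\perp)^0$. Hence $g\in E(P,P')$.
\item If $\Sigma$ contains a negative vector, then it has signature $(2,1)$ or $(3,1)$. The rotation groups of two distinct positive planes have finite common centralizer in $\SO(2,1)$ and in $\SO(3,1)$. So $J_g$ is the image of $\SO(\Sigma^\perp)$. In particular, it comes from a subgroup that fixes $P$ pointwise. Hence $J_g$ is compact at $v_0$ and at all other places of $S$, and $g\notin E(P,P')$.
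\end{enumerate}

Let $\xi\ne1$ lie in the closure of $G(k)$ in $\PP(\End\R^{2n})$, and represent it by a matrix of operator norm one. Choose $y'$ with $\langle y',y'\rangle=1$ and $\xi y'\notin\R y'$. The form $\langle\cdot,\xi y'\rangle$ is non-zero on $y'^\perp$, so it is unbounded on the one-sheeted hyperboloid of unit vectors there. Choose a unit vector $y\perp y'$ with $|\langle y,\xi y'\rangle|>1$.

Choose orthogonal positive planes through $y$ and $y'$, and approximate them by admissible $P,P'$. Then (a) holds for all $g$ near $1$. An isometry has operator norm at least one, so $|\langle y,gy'\rangle|>1$ for $g$ near $\xi$, and this persists when $y,y'$ are perturbed. Hence (b) holds for all $g$ near $\xi$. By compactness, every neighborhood of $1$ contains a finite intersection of these sets $E(P,P')$. \qed

\section{Definability of Zariski closed relations}\label{sec:rel}

\begin{theorem}\label{thm:AB}
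In cases (A) and (B), $\Gamma$ is Zariski-definable.
\end{theorem}

Fix $v_0$ and $\alpha$ as in Proposition \ref{prop:nbhd}. The center and the anisotropic simple factors of $M$ fix $[\eta]$, so they act on $V'$ by scalars. Hence the image of $M$ in $\PGL(V')$ is a $k$-simple adjoint group of $k$-rank one. Let $\mathfrak h$ be its Lie algebra over $k$.

Let $H$ and $H^+$ be the images of $M(k)$ and $\widetilde M(k)$. They are closed, and $H^+$ is open in $H$. We identify $h\in H$ with $h\pi\in\PP(\End V)$, so that $1\in H$ is the point $\pi$. By Lemma \ref{lem:mixing}, $H^+\subset\Gb$.

For $\xi\in\Gb$ such that $\pi\xi\pi$ is invertible on $V'$, put $\mu(\xi)=\pi\xi\pi$. By \eqref{eq:cell}, $\mu$ is a continuous map from an open neighborhood of $\pi$ to $H$. It is the identity on $H\cap\Gb$, and it is a homomorphism on $\Lambda$.

Fix a norm on $\mathfrak h$ and view $H$ inside $\GL(\mathfrak h)$. Let $O\subset H$ be a compact identity neighborhood on which the logarithm series converges and is inverse to the exponential. Note that $\log(hyh^{-1})=\Ad(h)\log y$ whenever $y,hyh^{-1}\in O$.

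Suppose that $g_1,\dots,g_N\in H^+$ span the algebra generated by $\Ad H$. Then there is $c>0$ such that
\begin{equation}\label{eq:AMS}
\max_j|\Theta\Ad(g_j)Y|\ge c\,\|\Theta\|\,|Y|\qquad(\Theta\in\End\mathfrak h,\ Y\in\mathfrak h).
\end{equation}
Indeed, since $\mathfrak h$ is irreducible, the left side is non-zero for $\Theta,Y\ne0$, and compactness applies. Arguments of this kind go back to Abels, Margulis and Soifer \cite{AMS}.

Fix a definable $\pi$-neighborhood $W$ such that $\mu$ is defined on $\overline W$ and $\mu(\overline W)\mu(\overline W)\subseteq O$.

\subsection{A uniformly definable base}

The formulas provided by Proposition \ref{prop:nbhd} depend on the neighborhood. We first remove this dependence.

\begin{proposition}\label{prop:base}
There is a uniformly definable collection $\mathcal U$ of $\pi$-neighborhoods such that every neighborhood of $\pi$ contains a member of $\mathcal U$.
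\end{proposition}

\begin{proof}
Fix $g_1,\dots,g_N$ as in \eqref{eq:AMS}. Choose a definable $\pi$-neighborhood $W_1$ such that $W^\circ$ contains both $\overline{W_1}$ and $\mu(\overline{W_1})^{-1}\mu(\overline{W_1})\mu(\overline{W_1})^{-1}$. Put $\Lambda_1=\Lambda\cap W_1$. By Lemma \ref{lem:mixing}, $\pi\in\overline{\Lambda_1}$. Then:
\begin{enumerate}[(a)]
\item For $t\in\Lambda_1$, we have $\mu(\overline{W_1})\subseteq(tWt)^\circ$. In particular, $tWt$ is a $\pi$-neighborhood.
\item If $t_n\to\pi$ and $x_n\in t_nWt_n$, then all limit points of $(x_n)$ lie in $\mu(\overline W)$.
\end{enumerate}
For $t\in\Lambda_1$ and $\bar h=(h_j,h_j')_{j\le N}\in\Gamma^{2N}$, let $X(t,\bar h)$ be the set of $x\in tWt$ that satisfy
\[
(\forall s\in\Lambda_1)\,(\exists y\in W_1\cap sWs)\ \bigwedge_j\big(h_jyh_j'\in W_1\ \wedge\ h_jyxh_j'\in W\big).
\]
Let $\mathcal U$ consist of the non-empty sets of this form.

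Suppose that $X(t,\bar h)\ne\emptyset$. Let $s\to\pi$ and pass to a subsequence of the witnesses. By (b), we get $y_n\in W_1$ converging to some $y\in\mu(\overline{W_1})$, with $h_jy_nh_j'\in W_1$ for all $j$ and $n$. So $h_jy\pi h_j'=h_jyh_j'\in W^\circ$. For every $x\in\Gamma$ close enough to $\pi$, we then have $x\in tWt$ and $h_jyxh_j'\in W^\circ$. Given such $x$ and any $s\in\Lambda_1$, the element $y_n$ is a witness for large $n$, by (a). Thus $X(t,\bar h)$ is a $\pi$-neighborhood.

Now let $b\in H^+$. Choose $t_n\to\pi$ in $\Lambda_1$, and tuples $\bar h_n$ with $h_{j,n}\to bg_j$ and $h'_{j,n}\to(bg_j)^{-1}$. For large $n$ we have $h_{j,n}\pi h_{j,n}'\in W_1^\circ$. Taking $x$ and $y$ close to $\pi$ shows that $X(t_n,\bar h_n)\in\mathcal U$.

Let $x$ be a limit point of a sequence $x_n\in X(t_n,\bar h_n)$. By (b), $x\in\mu(\overline W)$. In the defining condition, let first $s\to\pi$ and then $n\to\infty$, along subsequences. We obtain $y\in\mu(\overline W)$ such that the conjugates of $y$ and of $yx$ by each $bg_j$ lie in $\overline W\cap H\subseteq O$. Since $y,yx\in O$, inequality \eqref{eq:AMS} gives
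\[
|\log y|,\ |\log(yx)|\le C/\|\Ad b\|,
\]
with $C$ independent of $b$. The group $\Ad H^+$ is unbounded. So, given an open neighborhood of $\pi$, we can choose $b$ so that all such $x$ lie in it. It then contains $X(t_n,\bar h_n)$ for large $n$.
\end{proof}

\subsection{Differentiating words}

Fix a definable $\pi$-neighborhood $D\subseteq W$ with $\mu(D)^{-1}\subseteq W^\circ$. If $w$ is a group word whose letters are elements of $D$ and of $\Lambda$, let $w^\mu\in H$ be the result of replacing each letter $x$ by $\mu(x)$.

\begin{lemma}\label{lem:words}
For every word $w$, there is a first order condition on its letters, written $w\prec W$, such that
\[
w^\mu\in W^\circ\ \Longrightarrow\ w\prec W\ \Longrightarrow\ w^\mu\in\overline W .
\]
\end{lemma}

\begin{proof}
For $x_1,\dots,x_n\in W\cup\Lambda$ and $X\in\mathcal U\cup\{W\}$, write $(x_1,\dots,x_n)\prec X$ if $X'x_1X'\cdots x_nX'\subseteq X$ for some $X'\in\mathcal U$. As $y_0,\dots,y_n\to\pi$, the product $y_0x_1y_1\cdots x_ny_n$ tends to $\mu(x_1)\cdots\mu(x_n)$. So the two implications hold for positive words, with $X$ in place of $W$.

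Inverses of letters from $\Lambda$ are again letters from $\Lambda$. For a letter $x\in D$, replace $x^{-1}$ by a new letter $x'$. Let $w\prec W$ mean that, for some $X\in\mathcal U$, the resulting positive word is $\prec W$ whenever each $x'$ belongs to $W$ and satisfies $(x,x')\prec X$.

When $X$ is small, this condition forces $\mu(x')$ to be close to $\mu(x)^{-1}$, which gives the first implication. Since $\mu(x)^{-1}\in\overline W$, there is a sequence of $x'\in W$ with $\mu(x')\to\mu(x)^{-1}$. For any $X$, it eventually satisfies $(x,x')\prec X$. This gives the second implication.
\end{proof}

\begin{proposition}\label{prop:derivative}
Let $\varphi=\Ad\circ\mu$. For every non-commutative polynomial $p$ over $\Z$, the condition $p(\varphi(x_1),\dots,\varphi(x_m))=0$ is definable on $D^m$.
\end{proposition}

\begin{proof}
Write $p=\sum_l\epsilon_lw_l$, with monomials $w_l$ and $\epsilon_l=\pm1$. Consider the word $F(y)=\prod_l(w_lyw_l^{-1})^{\epsilon_l}$ in $x_1,\dots,x_m,y$. Put $\Theta=p(\varphi(x_1),\dots,\varphi(x_m))$ and $Y=\log\mu(y)$. As $Y\to0$,
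\begin{equation}\label{eq:taylor}
\log F(y)^\mu=\Theta Y+O(|Y|^2).
\end{equation}
The set $\mu(D)$ is dense in an identity neighborhood of $H$. So we can choose $\gamma_1,\dots,\gamma_N\in D$ such that \eqref{eq:AMS} holds for $g_j=\mu(\gamma_j)$. We claim that $\Theta=0$ if and only if
\begin{multline}\label{eq:test}
(\forall d'\in\Lambda)\,(\exists X\in\mathcal U)\,(\forall y\in X\cap D)\,(\forall d\in\Lambda)\\
\bigwedge_j(d\gamma_j)y(d\gamma_j)^{-1}\prec W\ \longrightarrow\ \bigwedge_j(d'd\gamma_j)F(y)(d'd\gamma_j)^{-1}\prec W .
\end{multline}

Assume that $\Theta=0$. By \eqref{eq:AMS}, the premise in \eqref{eq:test} implies that $\|\Ad\mu(d)\|\,|Y|$ is bounded by a constant. By \eqref{eq:taylor},
\[
|\Ad(\mu(d'd)g_j)\log F(y)^\mu|\le C\,\|\Ad\mu(d')\|\,|Y|,
\]
with $C$ independent of $d$ and $y$. If $X$ is small enough, the values of the words in the conclusion therefore lie in $W^\circ$.

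Assume that $\Theta Y_0\ne0$ for some $Y_0\in\mathfrak h$. The semisimple element $t_0$ of Setting \ref{set:pi} satisfies $\|\Ad\mu(t_0^n)\|\asymp\lambda^n$, for some $\lambda>1$. There is $c_1>0$ such that the premise holds for $d=t_0^n$ whenever $|Y|\le c_1\lambda^{-n}$.

Since $H^+\subset\Gb$, we can approximate exponentials of small multiples of $Y_0$ as closely as we like by elements of $\Gamma$. This gives $y_n\to\pi$ that satisfy the premise for $d=t_0^n$ and, by \eqref{eq:taylor}, have $|\log F(y_n)^\mu|\ge c_2\lambda^{-n}$. For $d'=t_0^q$, inequality \eqref{eq:AMS} gives
\[
\max_j|\Ad(\mu(d'd)g_j)\log F(y_n)^\mu|\ge c_3\lambda^q,
\]
with $c_3>0$ independent of $n$ and $q$. Fix $q$ so that $c_3\lambda^q>\max_O|\log|$. Then the conclusion fails for all large $n$, so \eqref{eq:test} is false.
\end{proof}

\subsection{Proof of Theorem \ref{thm:AB}}

\begin{lemma}\label{lem:dense}
Every $\pi$-neighborhood is Zariski dense in $G$.
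\end{lemma}

\begin{proof}
Choose a $\pi$-neighborhood $X_0$ whose Zariski closure $Z$ is minimal. Then $Z$ is the closure of every smaller $\pi$-neighborhood $X$. Since $XX\subseteq X_0$ for small $X$, the closed set $Z$ is a semigroup, and hence a group. It is infinite.

Let $\gamma\in U^-MU$ lie in the image of $\widetilde\Gamma$. Then $\mu(\gamma)\in H^+$, so there is $\gamma'\in\Gamma$ with $\mu(\gamma)\mu(\gamma')\in X_0^\circ$. For small $X$ we get $X\gamma X\gamma'X\subseteq X_0$. Hence $\gamma Z\gamma'\subseteq Z$, so $\gamma\gamma'\in Z$ and $\gamma$ normalizes $Z$. These $\gamma$ are Zariski dense and $G$ is simple, so $Z=G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:AB}]
Let $\Omega$ be the Zariski open set of $g$ for which $\pi g\pi$ is invertible on $V'$. Since $T$ is defined over $K$, both $\Omega$ and $\varphi=\Ad\circ\mu$ are defined over a number field contained in $k$. Choose a definable $\pi$-neighborhood $D_0$ with $D_0D_0D_0\subseteq D$. By Propositions \ref{prop:linear} and \ref{prop:derivative} and Lemma \ref{lem:dense}, $D_0$ is Zariski-definable.

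Let $d\in\Lambda$. As $d$ commutes with $\pi$, the set $D_0\cap d^{-1}D_0d$ is a $\pi$-neighborhood. By Lemma \ref{lem:dense}, it contains a basis $(x_j)$ of the matrix algebra of the adjoint representation. Being such a basis is a constructible condition, so it is definable on $D_0$. The element $d$ is the only point of $G$ that conjugates $(x_j)$ to $(dx_jd^{-1})$, so it is a constructible function of these two tuples. By Lemma \ref{lem:extend}, $D_0\cup\Lambda$ is Zariski-definable.

Let $\mathcal C$ be as in Lemma \ref{lem:mixing}. If $c\in\mathcal C$ and $\gamma\in\Gamma$ is close enough to $\pi c^{-1}$, then $\gamma c\pi\in D_0^\circ$. By compactness, there is a finite $\Phi\subset\Gamma$ such that $\mathcal C\pi\subseteq(\Phi D_0)^\circ$.

Write an element $\gamma\in\widetilde\Gamma$ as $cdc'$, with $c,c'\in\mathcal C$ and $d\in\widetilde\Lambda$. If $x\in\Gamma$ is close to $c'^{-1}\pi$, then $\gamma xd^{-1}$ is close to $cd\pi d^{-1}=c\pi$. So both $x$ and $\gamma xd^{-1}$ lie in $\Phi D_0$. The image of $\widetilde\Gamma$ is therefore contained in $\Phi D_0\Lambda D_0^{-1}\Phi^{-1}$. It has finite index in $\Gamma$, and Lemma \ref{lem:extend} completes the proof.
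\end{proof}

\section{Interpretation of a building}\label{sec:building}

\begin{theorem}\label{thm:C}
In case (C), $\Gamma$ is Zariski-definable.
\end{theorem}

We assume (C) throughout this section. Let $\sigma$ generate $\mathrm{Gal}(L/K)$, let $\chi$ be the corresponding quadratic character of $\mathrm{Gal}(\overline\Q/K)$, and let $l=\rank_LG\ge2$. A \emph{chamber} is a minimal $L$-parabolic of $G$. We write $c\sim_\alpha c'$ if the chambers $c$ and $c'$ lie in a common panel of type $\alpha$.

\begin{proposition}\label{prop:building}
The set of chambers, with the relations $\sim_\alpha$ and the action of $\Gamma$, is interpretable in $\Gamma$.
\end{proposition}

\subsection{Proof of Proposition \ref{prop:building}}

\begin{lemma}\label{lem:density}
If $J\subseteq G$ is a connected $K$-subgroup, then $J\cap\Gamma$ is Zariski dense in $J$.
\end{lemma}

\begin{proof}
Since $J$ is generated by $K$-tori, we may assume that it is a torus. By \eqref{eq:units}, the connected Zariski closure of $J\cap\Gamma$ has the same rank as $J$ at each place of $S$. At a complex place, this rank is the dimension.
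\end{proof}

For a chamber $c$, the group $c\cap\sigma c$ is defined over $K$, so it is reductive. Hence \emph{every chamber $c$ is opposite to $\sigma c$}. (Chambers opposite to their conjugates are the objects of Phan theory, see \cite{BGHS}.) Let $A_c$ be the unique maximal $L$-split torus in $c\cap\sigma c$. It is defined over $K$ and anisotropic, so the Galois group acts on its cocharacters by $\chi$. Conversely, if a maximal $L$-split torus is defined over $K$, then it equals $A_c$ for every chamber $c$ containing it.

Fix a chamber $c_0$. Let $\mathsf X\cong\Z^l$ be the cocharacter group of $A_{c_0}$. For a relative root $\gamma$, let $\mathsf X_\gamma\subset\mathsf X$ be its kernel. Conjugating $(c_0,A_{c_0})$ to $(c,A_c)$ by an element of $G(L)$ gives a canonical isomorphism $\iota_c$ from $\mathsf X$ onto the cocharacter group of $A_c$. For a simple root $\alpha$,
\begin{equation}\label{eq:adjacent}
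c\sim_\alpha c'\iff\iota_c=\iota_{c'}\text{ on }\mathsf X_\alpha .
\end{equation}
Indeed, the stabilizer $Q$ of the $\alpha$-panel of $c$ is the parabolic attached to $\iota_c(\lambda)$, for generic dominant $\lambda\in\mathsf X_\alpha$. Conversely, $\iota_c|_{\mathsf X_\alpha}$ is determined by $Q$ and its Levi subgroup $Q\cap\sigma Q$. Since the sum of two adjacent simple roots is a root,
\begin{equation}\label{eq:scalar}
\text{an automorphism of $\mathsf X\otimes\Q$ that preserves every root hyperplane is scalar.}
\end{equation}

A commutative subgroup of $G(K)$ is diagonalizable over a number field of bounded degree. Let $N$ kill the roots of unity in all such fields. Then the $N$th powers of such a subgroup have a torus as their Zariski closure.

\begin{definition}
A homomorphism $\phi:\mathsf X\to\Gamma$ is neat if it is the $N$th power of a homomorphism $\mathsf X\to\Gamma$. For a subgroup $\mathsf Y\subseteq\mathsf X$, put $C_\phi(\mathsf Y)=\Cent_G(\phi(\mathsf Y))$. The pattern of $\phi$ is the family $(C_\phi(\mathsf X_\gamma))_\gamma$.

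Let $\mathbb E=\overline\Q^\times\otimes\Q$ and $0\ne\epsilon\in\mathbb E$. A neat $\phi$ has type $(c,\epsilon)$ if $\phi(\mathsf X)\subset A_c$ and, for all $\lambda$, the class of $\phi(\lambda)$ in $A_c(\overline\Q)\otimes\Q$ is $\iota_c(\lambda)\otimes\epsilon$.
\end{definition}

Neat homomorphisms form a definable set of $l$-tuples. For neat $\phi$, the group $C_\phi(\mathsf Y)$ is the centralizer of a torus, so it is connected. By Lemma \ref{lem:density}, it is determined by the definable set $C_\phi(\mathsf Y)\cap\Gamma$. If $\phi$ has type $(c,\epsilon)$, then the Galois group acts on $\epsilon$ by $\chi$, and $c$ is determined by $\phi$ and $\epsilon$.

A complex place splits in $L$, so $L$ has a unit $u$ of infinite order and of norm one over $K$. The homomorphism $\phi_{c,u}(\lambda)=\iota_c(\lambda)(u)$ takes values in $G(K)$. For any finite set of chambers, we may replace $u$ by a power so that
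\begin{equation}\label{eq:exist}
\text{each $\phi_{c,u}$ takes values in $\Gamma$, is neat, and has type $(c,u)$.}
\end{equation}

\begin{lemma}\label{lem:start}
If $\phi$ is neat and has the pattern of $\phi_{c_0,u}$, then $\phi$ has type $(c_0,\epsilon)$ for some $\epsilon$.
\end{lemma}

\begin{proof}
Let $T_0\supseteq A_{c_0}$ be a maximal torus. For a root $\beta$ of $T_0$, let $\bar\beta$ be its restriction to $\mathsf X$. The group $\phi(\mathsf X_\gamma)$ is central in $C_\phi(\mathsf X_\gamma)$. So it lies in $T_0$ and is killed by every $\beta$ with $\bar\beta\in\Q\gamma$. By neatness, $\phi(\mathsf X)\subset T_0$.

Expand the class of $\phi$ in a $\Q$-basis of $\mathbb E$. Each coefficient is a linear map $\psi:\mathsf X\to X_*(T_0)\otimes\Q$ with $\beta\circ\psi\in\Q\bar\beta$ for all roots $\beta$. It is enough to show that $\psi$ is a multiple of the inclusion.

The sum $\rho$ of the vertices of a connected part of the absolute Dynkin diagram is a root. Start with a shortest path joining two vertices with distinct non-zero restrictions. Its interior vertices restrict to zero. So the condition for $\rho$ gives $q\in\Q$ with $\beta\circ\psi=q\bar\beta$ along the path.

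Now adjoin adjacent vertices $\beta$ one at a time. If $\bar\beta=0$, then $\beta\circ\psi=0$. Otherwise $\bar\beta$ and $\bar\rho$ are independent, since $\bar\rho$ involves two simple relative roots. The conditions for $\beta$ and $\rho+\beta$ then give $\beta\circ\psi=q\bar\beta$.
\end{proof}

For a simple root $\alpha$, call a neat $\phi$ \emph{$\alpha$-good} if the following first order conditions hold:
\begin{enumerate}[(a)]
\item $C_\phi(\mathsf X_\gamma)\ne C_\phi(\mathsf X)$, for every relative root $\gamma$.
\item No non-trivial element of $\Gamma$ centralizes all the groups $C_\phi(\mathsf X_\gamma)$ with $\gamma\notin\Q\alpha$.
\end{enumerate}
The homomorphisms in \eqref{eq:exist} are $\alpha$-good. For (b), note that the groups in question generate a subgroup containing the unipotent radicals of two opposite proper parabolics, so they generate $G$.

\begin{lemma}\label{lem:step}
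Let $\phi$ be $\alpha$-good, and suppose that it agrees on $\mathsf X_\alpha$ with a homomorphism of type $(c,\epsilon)$. Then $\phi$ has type $(c',\epsilon)$, for some $c'\sim_\alpha c$.
\end{lemma}

\begin{proof}
Let $T'$ be a maximal $K$-torus containing $\phi(\mathsf X)$. It contains the torus spanned by $\iota_c(\mathsf X_\alpha)$, which is the Zariski closure of $\phi(\mathsf X_\alpha)$.

Suppose that a root $\beta$ of $T'$ kills $\phi(\mathsf X_\gamma)$, with $\gamma\notin\Q\alpha$. Since $\mathsf X_\alpha+\mathsf X_\gamma$ has finite index in $\mathsf X$, the image of $\beta\circ\phi$ in $\mathbb E$ lies in $\Q\epsilon$. By (b) and Lemma \ref{lem:density}, such roots span $X^*(T')\otimes\Q$. Hence the class of $\phi$ is $\psi\otimes\epsilon$, for a linear map $\psi:\mathsf X\to X_*(T')\otimes\Q$ that equals $\iota_c$ on $\mathsf X_\alpha$.

As $\phi$ is $K$-rational, the Galois group acts on the image of $\psi$ by $\chi$. So this image spans an $L$-split $K$-torus $A'$, which contains $\phi(\mathsf X)$ by neatness. By (a), for every $\gamma$ there is a root $\beta$ such that $\beta\circ\psi$ is a non-zero multiple of $\gamma$. Thus $\psi$ is injective and $A'$ is a maximal $L$-split torus. Moreover, $\psi$ maps the root hyperplanes of $\mathsf X$ to root hyperplanes of $A'$, and it does so bijectively, by counting.

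The tori $A_c$ and $A'$ are conjugate by an $L$-point $g$ of the centralizer of $\iota_c(\mathsf X_\alpha)$. Put $c''=gc$, so that $A_{c''}=A'$. The map $\tau=\iota_{c''}^{-1}\psi$ permutes the root hyperplanes and fixes $\mathsf X_\alpha\ne0$ pointwise. By \eqref{eq:scalar}, any map with these two properties has finite order. So one of $\tau$ and $s_\alpha\tau$ has determinant one. It is then unipotent of finite order, hence trivial. Therefore $\psi=\iota_{c'}$ for a chamber $c'$ containing $A'$, and $c'\sim_\alpha c$ by \eqref{eq:adjacent}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:building}]
Let $m$ be the diameter of the building. A \emph{chain} consists of simple roots $\alpha_1,\dots,\alpha_m$ and neat homomorphisms $\phi_0,\dots,\phi_m$, where $\phi_0$ has the pattern of $\phi_{c_0,u}$ and, for $j\geq1$, $\phi_j$ is $\alpha_j$-good and agrees with $\phi_{j-1}$ on $\mathsf X_{\alpha_j}$. The set of chains is definable.

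By Lemmas \ref{lem:start} and \ref{lem:step}, the $\phi_j$ have types $(c_j,\epsilon)$ with a common $\epsilon$, and $c_{j-1}\sim_{\alpha_j}c_j$. We say that the chain represents $c_m$. By \eqref{eq:exist}, every chamber is represented.

Call two chains similar if they have the same roots $\alpha_j$ and the same patterns. Similar chains give the same gallery. Indeed, the pattern determines $A_{c_j}$ and the image of each root hyperplane. By \eqref{eq:scalar}, it determines $\iota_{c_j}$ up to sign, and so it determines $c_j$ up to $\sigma$. Since $l\ge2$, the opposite chambers $c_j$ and $\sigma c_j$ cannot both lie in the $\alpha_j$-panel of $c_{j-1}$.

Suppose that two chains represent $c$ and $c'$. Then $c\sim_\alpha c'$ if and only if they are similar to chains $(\phi_j)$ and $(\phi_j')$ with $\phi_0=\phi_0'$ and $\phi_m=\phi_m'$ on $\mathsf X_\alpha$. One direction follows from \eqref{eq:adjacent}, because $\phi_0=\phi_0'$ forces a common $\epsilon$. The other follows from \eqref{eq:exist}. In the same way, for $\gamma\in\Gamma$, the relation $c'=\gamma c$ is expressed by $\phi_0=\phi_0'$ and $\phi_m'=\gamma\phi_m\gamma^{-1}$. Taking $\gamma=1$ defines equality.
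\end{proof}

\subsection{Proof of Theorem \ref{thm:C}}

Gallery distance is definable, and therefore so are opposition and the projections between panels. Fix a simple root $\alpha$, and let $\mathfrak p$ be the $\alpha$-panel of $c_0$. Its stabilizer acts on it through $H(L)$, where $H$ now denotes the $L$-simple adjoint quotient of $L$-rank one of the stabilizer. The action of $H(L)$ on $\mathfrak p$ is faithful. Let $N^\pm\subset H$ be the root groups of $\pm\alpha$, including $\pm2\alpha$.

If two panels are opposite to a panel $\mathfrak q$, then the composite of the projections from the first to $\mathfrak q$ and from $\mathfrak q$ to the second is induced by an element of the unipotent radical of the stabilizer of $\mathfrak q$. So the composites of projections between opposite panels
\[
\mathfrak p\to\mathfrak q\to\mathfrak r\to\mathfrak q'\to\mathfrak p
\]
form a uniformly definable collection $\mathcal H\subseteq H(L)$ of permutations of $\mathfrak p$.

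The collection $\mathcal H$ contains $N^+(L)$, by an argument familiar from Moufang polygons (cf.\ \cite{Kn}). Take $\mathfrak r=s_\beta\mathfrak p$, where $\beta$ is a simple root adjacent to $\alpha$, and take $\mathfrak q$ opposite to both $\mathfrak p$ and $\mathfrak r$. An element $x$ of the root group of $\alpha$ in $G(L)$ fixes $\mathfrak r$ pointwise, because $s_\beta\alpha$ is positive and not a multiple of $\alpha$. Projections are equivariant, so the composite with $\mathfrak q'=x\mathfrak q$ is $x|_{\mathfrak p}$. Similarly, $N^-(L)\subseteq\mathcal H$.

Take $t\in A_{c_0}\cap\Gamma$ such that $\alpha(t)$ is not a root of unity. Then $x\mapsto[t,x]$ maps the stabilizer of $c_0$ in $H(L)$ into $N^+(L)$, and it maps $N^+(L)$ onto itself. Hence
\[
N^+(L)=\{[t,x]\mid x\in\mathcal H,\ xc_0=c_0\}
\]
is definable. So are $N^-(L)$ and the center $Z$ of $N^+(L)$. The group $Z$ is an $L$-vector space. Over $\overline\Q$, it is the sum of the modules for $c_0\cap\sigma c_0$ generated by the highest root vectors of the simple factors of $H$. These modules are irreducible, pairwise non-isomorphic and Galois conjugate. So $Z$ is irreducible over $L$.

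Let $\Omega$ be the big cell of elements $g=u^-zu^+$, where $z\in c_0\cap\sigma c_0$ and $u^+,u^-$ lie in the unipotent radicals of $c_0,\sigma c_0$. Let $\varphi(g)\in\GL(Z)$ be the action of $z$. The set $D=\Gamma\cap\Omega$ is definable: it consists of the $\gamma$ for which $\gamma c_0$ is opposite to $\sigma c_0$.

For $\gamma\in D$, the composite $\mathfrak p\xrightarrow{\gamma}\gamma\mathfrak p\to\sigma\mathfrak p\to\mathfrak p$ is $n^-zn^+$, where $n^\pm\in N^\pm(L)$ are the images of $u^\pm$. The element $zn^+$ is the only member of $N^-(L)\,n^-zn^+$ that fixes $c_0$, and it acts on $Z$ by conjugation as $\varphi(\gamma)$. So the map $D\times Z\to Z$, $(\gamma,x)\mapsto\varphi(\gamma)x$, is definable.

Addition in $Z$ is definable too. Hence all relations $p(\varphi(\gamma_1),\dots,\varphi(\gamma_m))=0$ are definable, and Proposition \ref{prop:linear} applies with $D_0=\Gamma$. \qed

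\section{Bi-interpretation}\label{sec:bi}

Theorem \ref{thm:cases} follows from Theorems \ref{thm:AB} and \ref{thm:C} and Proposition \ref{prop:criterion}. One more fact is needed for Theorem \ref{thm:main}.

\begin{lemma}\label{lem:L}
If $G$ is not of absolute type $A$, then $\rank_LG\ge2$ for some quadratic extension $L/K$.
\end{lemma}

\begin{proof}
We take $L$ totally imaginary, and may prescribe its completions above finitely many finite places.

Suppose that $G$ is classical. Choose $L$ to split the quaternion algebra in the definition of $G$, if there is one. In type $C_n$, $n\ge2$, the group then splits. In types $B_n$, $n\ge3$, and $D_n$, $n\ge4$, we get a quadratic form in at least $7$ variables over $L$. By the Hasse--Minkowski theorem, its Witt index is at least $2$.

For the remaining types we use Harder's theorem \cite{Har}: a semisimple group over a number field has a parabolic of a given Galois-stable type if it has one over every completion. By the tables of $p$-adic indices \cite{Ti}, groups of types $G_2$, $F_4$ and $E_8$ split over all completions of $L$. In Bourbaki's numbering, the vertices $2,4$ of $E_6$ and the vertices $1,3$ of $E_7$ are distinguished over all completions of $L$.

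Finally, let $G$ be a triality form, with cubic field $K_1$. At a finite place, $G$ is quasi-split if and only if its Tits algebras split, and these are classes of quaternion algebras over the factors of $K_1\otimes K_v$. At each of the finitely many finite places where they do not split, take $L\otimes K_v$ to be a quadratic field that is not a factor of $K_1\otimes K_v$. Then $G_L$ is quasi-split at all places. So it is quasi-split, and its rank is $2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume that none of (A), (B), (C) holds. Since (A) fails, every $v\in S_0$ is complex, or is real with $G(K_v)$ locally isomorphic to $\SL_n(\mathbb H)$, $\SO(2n-1,1)$ or $E_6^{-26}$. If $G$ has type $A$, this is case (i), as $\SO(5,1)$ is locally $\SL_2(\mathbb H)$.

Otherwise, Lemma \ref{lem:L} and the failure of (C) show that $K$ has no complex place. So $G$ has type $E_6$, which is case (ii), or type $D_n$ with $n\ge4$. In the latter case, the failure of (B) leaves only (iii).
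\end{proof}

\begin{thebibliography}{BGHS}
\bibitem[AMS]{AMS} H. Abels, G. A. Margulis and G. A. Soifer, Semigroups containing proximal linear maps, Israel J. Math. 91 (1995).
\bibitem[ALM]{ALM} N. Avni, A. Lubotzky and C. Meiri, First order rigidity of non-uniform higher rank arithmetic groups, Invent. Math. 217 (2019), 219--240.
\bibitem[AM]{AM} N. Avni and C. Meiri, On the model theory of higher rank arithmetic groups, Duke Math. J. 172 (2023), 2537--2590; arXiv:2008.01793.
\bibitem[AM2]{AM2} N. Avni and C. Meiri, Conjugacy width in uniform higher rank arithmetic groups of orthogonal type, arXiv:2304.13173.
\bibitem[BGHS]{BGHS} C. Bennett, R. Gramlich, C. Hoffman and S. Shpectorov, Curtis--Phan--Tits theory, in Groups, Combinatorics and Geometry (Durham, 2001), World Scientific, 2003.
\bibitem[BT]{BT} A. Borel and J. Tits, Groupes r\'eductifs, Publ. Math. IH\'ES 27 (1965).
\bibitem[EM]{EM} G. A. Edgar and C. Miller, Borel subrings of the reals, Proc. Amer. Math. Soc. 131 (2003).
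\bibitem[Har]{Har} G. Harder, Bericht \"uber neuere Resultate der Galoiskohomologie halbeinfacher Gruppen, Jber. Deutsch. Math.-Verein. 70 (1967/68).
\bibitem[Hel]{Hel} S. Helgason, Differential Geometry, Lie Groups, and Symmetric Spaces, Academic Press, 1978.
\bibitem[HM]{HM} R. Howe and C. Moore, Asymptotic properties of unitary representations, J. Funct. Anal. 32 (1979).
\bibitem[Kh]{Kh} A. Khelif, Bi-interpr\'etabilit\'e et structures QFA: \'etude de groupes r\'esolubles et des anneaux commutatifs, C. R. Math. Acad. Sci. Paris 345 (2007).
\bibitem[Kn]{Kn} N. Knarr, Projectivities of generalized polygons, Ars Combin. 25B (1988).
\bibitem[Mar]{Mar} G. A. Margulis, Discrete Subgroups of Semisimple Lie Groups, Springer, 1991.
\bibitem[PR]{PR} V. Platonov and A. Rapinchuk, Algebraic Groups and Number Theory, Academic Press, 1994.
\bibitem[PrRa]{PrRa} G. Prasad and M. S. Raghunathan, Cartan subgroups and lattices in semi-simple groups, Ann. of Math. 96 (1972).
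\bibitem[Rob]{Rob} J. Robinson, The undecidability of algebraic rings and fields, Proc. Amer. Math. Soc. 10 (1959).
\bibitem[Sel]{Sel} Z. Sela, Diophantine geometry over groups VIII: Stability, Ann. of Math. 177 (2013).
\bibitem[Ti]{Ti} J. Tits, Classification of algebraic semisimple groups, Proc. Sympos. Pure Math. 9, Amer. Math. Soc., 1966.
\end{thebibliography}

\end{document}
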